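# The two-dimensional stationary Navier–Stokes equations past a symmetric obstacle: uniqueness at rest implies existence at every Reynolds number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an alternative for Leray's problem of steady plane flow past a symmetric obstacle. Either the problem is solvable for every prescribed velocity at infinity along the axis of symmetry, or the problem with zero data has a nonzero solution. The main step is an unconditional compactness theorem: among symmetric solutions with bounded Dirichlet integral, the velocity at infinity is continuous at every solution for which it is not zero. We show that a discontinuity would be carried by finitely many large Sadovskii eddies, and that these would dissipate more energy than is available.

## 1. Main results

We study the exterior problem

$$
-\Delta u+u\cdot\nabla u+\nabla\Pi=0,\quad \operatorname{div}u=0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega, \tag{1.1}
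$$

$$
u(z)\to\lambda e_1\quad\text{as }|z|\to\infty. \tag{1.2}
$$

Here $z=(x,y)$ and $\Omega=\mathbb R^2\setminus K$. The obstacle $K$ is the closure of a smooth, bounded, simply connected domain that is symmetric about the $x$-axis. We write $B_r$, $S_r$ for the disc and circle of radius $r$ about the origin, and $\mathbb H=\{y>0\}$. By scaling we assume $K\subset B_1$, so that $\lambda$ plays the role of the Reynolds number.

Subsection 1.1 reviews earlier work, and Subsection 1.2 states the two main theorems. In Subsection 1.3 we prove an inequality for Euler flows on which both rest. Subsection 1.4 discusses the problem with zero data. The main theorems are proved in Sections 2 and 3.

### 1.1. Related works

He and Liao [HL, Appendix A] constructed steady flows of inhomogeneous fluids in plane exterior domains. They point out that the construction does not identify the velocity at infinity, and that this question is unresolved even for constant density and viscosity. We address that classical case.

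Leray [L] obtained solutions of (1.1) with finite Dirichlet integral, but could not verify (1.2). Finn and Smith [FS] solved (1.1)–(1.2) for small $\lambda$. By the work of Gilbarg and Weinberger [GW], Amick [A], and Korobkov, Pileckas and Russo [KPR1, KPR2], Leray's solution is nontrivial and has some limit at infinity. Korobkov and Ren [KR] showed that this limit is the prescribed one for small $\lambda$; see also [GKR]. For large $\lambda$ the problem is open [KZ].

The closest result to ours is due to Galdi [G, Chapter XII]. For symmetric obstacles he proved that, if the problem with $\lambda=0$ has only the zero solution, then (1.1)–(1.2) is solvable for an *unbounded set* of $\lambda$. This does not give a solution for any specified large $\lambda$. We obtain every $\lambda$.

Our analysis is guided by the Prandtl–Batchelor theory [Bat] and by the formal descriptions of high Reynolds number wakes of F. T. Smith [Sm] and Chernyshenko [Ch]. In these, the wake contains a touching pair of uniform vortices, introduced by Sadovskii [Sa], surrounded by a recirculating shear layer. Such pairs were constructed rigorously in [CJS, HT]. We need neither their existence nor their uniqueness.

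### 1.2. Existence and compactness results

#### 1.2.1. Symmetric solutions

**Definition 1.1.** We denote by $\mathcal S$ the set of smooth solutions of (1.1) with $u_1$ even in $y$, $u_2$ odd in $y$, and $D(u):=\int_\Omega|\nabla u|^2<\infty$.

We extend $u\in\mathcal S$ by zero to $K$ and write $u=\nabla^\perp\psi=(\psi_y,-\psi_x)$, with $\psi$ odd in $y$ and zero on $K$. The vorticity $\omega=\Delta\psi$ is odd in $y$, and $\int\omega^2=D(u)$. With
$$L=\Delta-u\cdot\nabla,\qquad L^*=\Delta+u\cdot\nabla,$$
we have in $\Omega$
$$
L\omega=0,\qquad L\big(\Pi+\tfrac12|u|^2\big)=\omega^2,\qquad L^*\phi(\psi)=\phi''(\psi)|u|^2+\phi'(\psi)\,\omega .
$$

The drag is
$$F(u)=-\int_\Omega\big(\nabla u:\nabla V+(u\cdot\nabla u)\cdot V\big),$$
where $V$ is any smooth solenoidal field supported in $B_2$ and equal to $e_1$ near $K$. Choosing for $V$ the Leray–Hopf extension gives, for every $\varepsilon>0$,
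$$
|F(u)|\le\varepsilon D(u)+C_\varepsilon D(u)^{1/2}. \tag{1.3}
$$

#### 1.2.2. Known facts

We use the following four results.

**(K1)** [GW, A, KPR1] If $u\in\mathcal S$, then, uniformly as $|z|\to\infty$, the pressure has a limit, $\omega\to0$, and $u\to\ell(u)e_1$ for some $\ell(u)\in\mathbb R$.

**(K2)** [Saz, S, Bab, Cl], see also [G, Chapter XII]. If $\ell=\ell(u)\ne0$, then $D(u)=\ell F(u)$. If $\ell>0$, then for some $\kappa>0$, as $r=|z|\to\infty$,
$$
\omega=-\frac{F(u)}{2\pi}\,\partial_y\big(e^{\ell x/2}K_0(\ell r/2)\big)+o(r^{-1})\,e^{-\kappa(r-x)},
$$
where $K_0$ is the modified Bessel function. The leading term is positive in $\mathbb H$. Hence the positive and negative parts $\omega_\pm$ satisfy
$$
\frac1r\int_{\mathbb H\cap B_{2r}\setminus B_r}(1+y)\,\omega_+=O(1),\qquad \frac1r\int_{\mathbb H\cap B_{2r}\setminus B_r}(1+y)\,\omega_-=o(1). \tag{1.4}
$$

**(K3)** [GKR] Let $u$ solve the Navier–Stokes equations in the annulus $r_1\le|z|\le r_2$. Let $\bar u(r)$ be its mean over $S_r$, and $m=\max_i|\bar u(r_i)|$. Then
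$$|\bar u(r_1)-\bar u(r_2)|\le C\big(1+(r_1m)^{-1}\big)\|\nabla u\|_{L^2},$$
with a universal $C$. Together with Poincaré's inequality, this gives for solutions vanishing on $\partial\Omega$
$$
|\bar u(r)|\le C\big(D(u)^{1/2}+D(u)^{1/4}\big),\qquad r\ge2. \tag{1.5}
$$

**(K4)** [CLMS] If $\nabla v\in L^2(\mathbb R^2)$, then $\Delta P_0=2\det\nabla v$ has a continuous solution tending to zero at infinity, with $\|P_0\|_\infty+\|\nabla P_0\|_2\le C\|\nabla v\|_2^2$.

#### 1.2.3. Statements

**Theorem 1.2 (Existence).** *For every symmetric obstacle at least one of the following holds.*

1. *For every $\lambda\in\mathbb R$, problem (1.1)–(1.2) has a solution in $\mathcal S$.*
2. *There is a nonzero $u\in\mathcal S$ with $\ell(u)=0$.*

**Theorem 1.3 (Compactness).** *Let $u_k\in\mathcal S$ satisfy $\sup_kD(u_k)<\infty$ and $u_k\to u$ in $L^2_{\rm loc}$. If $\ell(u)\neq0$, then*
$$\ell(u_k)\to\ell(u)\qquad\text{and}\qquad\nabla u_k\to\nabla u\ \text{ in }L^2(\Omega).$$

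**Remark 1.4.** Neither theorem has a smallness assumption. We do not exclude the second alternative of Theorem 1.2, so we do not solve Leray's problem unconditionally. That alternative describes a steady motion with no force, no boundary velocity and no velocity at infinity. Its impossibility is the Liouville conjecture going back to Amick [A]. Theorem 1.2 shows that this conjecture is the only remaining obstruction for symmetric obstacles, such as the circular cylinder.

### 1.3. Sadovskii flows

The next theorem describes the Euler flows that will arise at large scales. Its proof uses the symmetrization idea of [GPSY], the lift to four dimensions as in [Bu], and moving planes [GNN].

**Theorem 1.5.** *Let $\psi\in C^1(\mathbb R^2)$ be odd in $y$, with $v=\nabla^\perp\psi\in L^\infty$, $\nabla v\in L^2$ and $\varpi=\Delta\psi\in L^\infty$. Assume that in $\mathbb H$ the function $\varpi$ is nonnegative, not identically zero, and constant on each component of $\{\psi\ne0\}$. Assume also that $\psi>0$ somewhere in $\mathbb H$.*

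*(i) We have $v\to we_1$ at infinity, with $0<w\le C\|\varpi\|_2$ and $C$ universal. In $\mathbb H$, $\varpi=\gamma\mathbf 1_E$, where $\gamma>0$ and*
$$E=\mathbb H\cap\{\psi<0\}=\{a^-<x<a^+,\ 0<y<f(x)\}.$$
*The function $f$ is continuous, vanishes at $a^\pm$, and has a $C^1$ graph $\Gamma$ over $(a^-,a^+)$. Moreover $v_1>0$ on $\Gamma\cup(\overline{\mathbb H}\setminus\overline E)$, $v_1<0$ on $(a^-,a^+)\times\{0\}$, and $v_1<w$ on the $x$-axis.*

*(ii) Let $x_0<a^-$, and define $t>0$ by $t^2=\int_\Gamma|v|\,dl\Big/\int_{x_0}^{a^-}v_1(x,0)\,dx$. Then*
$$
\frac{w}{v_1(x_0,0)}<1+\frac{t-\arctan t}{\pi}. \tag{1.6}
$$

*Proof.* **Step 1. The vorticity has compact support.** In $\mathbb H$ the function $\psi$ is subharmonic and $|\psi|\le Cy$. The Riesz decomposition gives
$$\psi=wy-G\varpi,\qquad G(z,z')=\frac1{4\pi}\log\Big(1+\frac{4yy'}{|z-z'|^2}\Big),$$
and $w>0$ because $\psi$ is somewhere positive. The potential $G\varpi$ is nonnegative and Lipschitz. By dominated convergence,
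$$\frac1r\int_0^\pi G\varpi(re^{i\theta})\sin\theta\,d\theta=\frac12\int_{\mathbb H}\frac{\varpi\,y}{\max(r,|z|)^2}\to0\quad(r\to\infty).$$
Therefore
$$
\psi(rz)/r\to wy\quad\text{locally uniformly.} \tag{1.7}
$$

By the Phragmén–Lindelöf principle, $\psi$ grows linearly along some sequence in each component of $\mathbb H\cap\{\psi>0\}$. Such a component has infinite area, so $\varpi=0$ on it. Also $\varpi=0$ a.e. on $\{\psi=0\}$.

The function $\varpi\psi$ is Lipschitz with gradient $\varpi\nabla\psi$. Hence $P=\varpi\psi-\frac12|v|^2$ satisfies $\nabla P=-v\cdot\nabla v\in L^2$, and by (K4) it has a limit at infinity. By (1.7), $\psi$ is harmonic far out in a cone about the positive $y$-axis, and $v\to we_1$ along that axis. Thus
$$|v|^2=w^2+2\varpi\psi+o(1)\quad\text{as }|z|\to\infty.$$

Suppose that $z\in E$ is far away, and that $\varpi=\gamma'$ on its component. Put $\rho=\min(|z|/4,1/\gamma')$. Follow a curve of steepest descent of $\psi$ from $z$ for length $\rho$, stopping earlier if $|v|\le w/2$. In both cases $\psi\le-\rho/C$ at the endpoint. If $\rho=|z|/4$, this contradicts (1.7). If $\rho=1/\gamma'$, the component contains a disc of radius $1/(C\gamma')$ within distance $|z|/2$ of $z$. For large $|z|$ this contradicts $\varpi\in L^2$.

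So $E$ is bounded, $v\to we_1$, and $\varpi>0$ on $E$ by the maximum principle.

**Step 2. Monotonicity in $x$.** For $z\in E$ let $m(z)$ be the abscissa of the midpoint of the maximal horizontal interval of $E$ through $z$. On each such interval $m$ and $\varpi$ are constant, and $\psi$ vanishes at both ends. Hence
$$0=-2\int_E\varpi\,m\,\psi_x=\iint_{E\times E}\varpi(z)\varpi(z')\big(m(z)-m(z')\big)\,\partial_xG(z,z').$$
The kernel $G$ is strictly decreasing in $|x-x'|$. So the integral of $\partial_xG$ over two intervals with midpoints $m\ne m'$ has the sign of $m'-m$. It follows that $m$ is constant a.e., and after a translation $m=0$.

Consequently $T:=G\varpi/y=w-\psi/y$ is even in $x$ and strictly decreasing in $|x|$, for every $y\ge0$.

**Step 3. Monotonicity in $y$.** Regard $T$ as a function of $X=(x,Y)\in\mathbb R\times\mathbb R^3$, with $y=|Y|$. It is the Newtonian potential of $\varrho=\varpi/|Y|$. It is continuous, and $C^1$ where $Y\neq0$. Put $\mathcal E=\{T>w\}\subset\mathbb R^4$, and let $X^b$ be the reflection of $X$ in $\{Y_1=b\}$.

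Call $b>0$ *good* if $T(X)\le T(X^{b'})$ whenever $X\in\overline{\mathcal E}$ and $Y_1>b'\ge b$. Large $b$ are good, and goodness is a closed condition.

Let $b$ be good, and let $X\in\mathcal E$ have $Y_1>b$. The segment from $X$ to $X^b$ lies in $\mathcal E$, so for a.e. such $X$ the function $\varpi$ has the same value at both ends. Hence $\varrho(X)\le\varrho(X^b)$ a.e. in $\{Y_1>b\}$. Equality cannot hold a.e., since $\varrho$ has compact support and is even in $Y_1$. The potential representation now gives $T(X)<T(X^b)$ for $Y_1>b$, and $\partial_{Y_1}T<0$ on $\{Y_1=b\}$. By compactness of $\overline{\mathcal E}$, slightly smaller values of $b$ are good.

Thus every $b>0$ is good, and $T_y<0$ in $\mathbb H$. Therefore $E$ is connected and has the stated form. The signs of $v_1$ follow from $v_1=w-T-yT_y$. Finally,
$$w=T(a^+,0)\le\frac\gamma\pi\int_E\frac{dz}{|z-(a^+,0)|}\le C\gamma|E|^{1/2}.$$
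This proves (i).

**Step 4. The eddy is elongated along the axis.** Put
$$A=(x\partial_{Y_1}-Y_1\partial_x)T,\qquad B=-\partial_{Y_1}T,\qquad d\mathfrak m=\frac{\gamma\,d\mathcal H^3|_{\partial\mathcal E}}{|Y|\,|\nabla T|}.$$
The function $\varrho=\gamma\mathbf 1_{\mathcal E}/|Y|$ has bounded variation. Differentiating $-\Delta T=\varrho$ gives
$$-\Delta A=A\mathfrak m-\gamma\frac{xY_1}{|Y|^3}\mathbf 1_{\mathcal E},\qquad-\Delta B=B\mathfrak m+\gamma\frac{Y_1}{|Y|^3}\mathbf 1_{\mathcal E}.$$
The potentials of these measures are continuous where $Y\ne0$, so the corresponding representations hold pointwise there.

Let $\mathcal N$ be the Green operator of $\{Y_1>0\}$, and put $A^*=A_+\mathbf 1_{\{x>0\}}$ on this half-space. Since $B$ is odd in $Y_1$, we have $B>\mathcal N(B\mathfrak m)$, and $B>0$ by Step 3. The function $A$ is odd in both $x$ and $Y_1$, and the Green function of the quarter-space is smaller than that of the half-space. Hence $A^*\le\mathcal N(A^*\mathfrak m)$.

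The integral $\int A^*B\,d\mathfrak m$ is finite, because $|A|\le C/y$ and $\Gamma$ has finite length. If it were positive, we would have
$$\int A^*B\,d\mathfrak m\le\int A^*\,\mathcal N(B\mathfrak m)\,d\mathfrak m<\int A^*B\,d\mathfrak m.$$
So $\partial_\theta T\le0$ on $\Gamma\cap\{x>0\}$, in plane polar coordinates. Since $\partial_rT<0$, the curve $\Gamma$ is a polar graph whose radius is nonincreasing for $0\le\theta\le\pi/2$.

**Step 5. Comparison with the flow past a disc.** Let $g$ map $\{|\zeta|>1\}$ conformally onto the complement of $\overline E$ and its mirror image, with $g(\zeta)\sim\varkappa\zeta$ and $\varkappa>0$. Then
$$\psi\circ g=w\varkappa\operatorname{Im}(\zeta+\zeta^{-1}).$$

By symmetry, $h=\log|g(\zeta)/(\varkappa\zeta)|$ is a harmonic function of $\sigma=\zeta^{-2}$ in the unit disc, with $h(0)=0$. By Step 4 its boundary values are a nonincreasing function of $|\arg\sigma|$. By the layer-cake and Poisson formulas, $h'$ is on $(0,1)$ a nonnegative superposition of the functions $(1-2\sigma\cos\alpha+\sigma^2)^{-1}\sin\alpha$, with $0<\alpha<\pi$. For $0<\sigma'<\sigma<1$,
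$$\frac{1-2\sigma\cos\alpha+\sigma^2}{1-2\sigma'\cos\alpha+\sigma'^2}\le\frac{(1+\sigma)^2}{(1+\sigma')^2}.$$
Integration in $\sigma'$ gives $h\le\sigma(1+\sigma)h'\le2\sigma h'$. Thus, for real $\zeta$,
$$g'(\zeta)=\varkappa e^h(1-2\sigma h')\le\varkappa e^{h-2\sigma h'}\le\varkappa.$$

Write $x_0=g(-e^{2p})$ with $p>0$. Then $v_1(x_0,0)\ge w(1-e^{-4p})$. The two integrals defining $t$ are increments of the velocity potential, equal to $4w\varkappa$ and $4w\varkappa\sinh^2p$. So $t=1/\sinh p$, and
$$
\frac w{v_1(x_0,0)}-1\le\frac1{e^{4p}-1}=\int_p^\infty\frac{dq}{4\sinh^2q\,\cosh^2q}<\int_p^\infty\frac{dq}{\pi\sinh^2q\,\cosh q}=\frac{t-\arctan t}\pi.\qquad\square
$$

### 1.4. Further discussion of the problem with zero data

A solution as in the second alternative of Theorem 1.2 must have vorticity of both signs arbitrarily far out in $\mathbb H$.

**Proposition 1.6.** *If $u\in\mathcal S$, $\ell(u)=0$, and $\omega$ does not change sign in $\mathbb H\setminus B_R$ for some $R\geq 2$, then $u=0$.*

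*Proof.* After a reflection in $x$ we may assume $\omega\ge0$ there. Since $\psi=o(|z|)$, the Phragmén–Lindelöf principle gives $\psi\le Cy/|z|^2$ in $\mathbb H\setminus B_R$.

For $\varepsilon>0$ let $\beta=\operatorname{sgn}(\omega)(|\omega|-\varepsilon)_+$. It has bounded support, and $L\beta$ is a nonnegative measure in $\mathbb H\setminus\overline{B_R}$. Let $\chi_\rho$ be a cutoff equal to $1$ near $\overline{B_\rho}$ and supported in $B_{2\rho}$. For $\rho\ge2R$,
$$\int_{\mathbb H}\beta\,L^*\big((1-\chi_\rho)\psi\big)\le\frac C\rho\int_{\mathbb H}(1-\chi_R)\,d(L\beta)=-\frac C\rho\int_{\mathbb H}\beta\,L^*\chi_R\le\frac{C'}\rho.$$
As $\varepsilon\to0$, we have $\int_{\mathbb H}\beta L^*(\chi_\rho\psi)\to\int_{\mathbb H}\omega L^*(\chi_\rho\psi)=0$, because $\psi$ and $\nabla\psi$ vanish on $\partial\Omega$. Since $L^*\psi=\omega$, adding gives $\int_{\mathbb H}\omega^2\le C'/\rho$. Let $\rho\to\infty$. $\square$

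## 2. Proof of Theorem 1.3

By Stokes regularity $u_k\to u$ in $C^\infty_{\rm loc}(\overline\Omega)$. So $u\in\mathcal S$ and $F(u_k)\to F(u)$. Reflecting in $x$ if necessary, we assume $w_0:=\ell(u)>0$. By (K2) it suffices to show $\ell(u_k)\to w_0$ along a subsequence of any given subsequence.

We pass to subsequences freely and often omit the index $k$. We write $a_k\ll b_k$ if $b_k/a_k\to\infty$. Constants do not depend on $k$.

Subsections 2.1–2.3 split the far field into annuli of nearly uniform flow, separated by finitely many Sadovskii eddies. Subsection 2.4 shows that there are no eddies.

### 2.1. Uniform bounds and a crossing lemma

**Lemma 2.1.** *We have $|u_k|\le C$ in $\Omega$, and for $c>0$*
$$
\int_{\{c/2<|\psi|<c\}}|\nabla\omega|^2\le Cc^{-2}. \tag{2.1}
$$
*For every disc $\mathcal B$ of radius $r$ and every interval $J$,*
$$
\int_{\mathcal B\cap\{\psi\in J\}}|u_k|^2\le C|J|\,r. \tag{2.2}
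$$

*Proof.* Normalize $\Pi$ to have mean zero on $S_2$, and take $P_0$ from (K4). By (K1), $\Pi-P_0$ is a bounded harmonic function outside $B_2$, so it is controlled by its values on $S_2$. Thus $|\Pi|\le C$ there. By (1.5), $|\ell(u_k)|\le C$. The maximum principle for $\Pi+\frac12|u_k|^2$ now bounds $u_k$.

For (2.1), take a cutoff $\phi$ vanishing near $0$, equal to $1$ on $\{c/2\le|\cdot|\le c\}$, with $|\phi'|\le C/c$. Test $L\omega=0$ with $\omega\phi(\psi)^2\chi_\rho^2$ and let $\rho\to\infty$. This gives $\int\phi^2|\nabla\omega|^2\le4\int\omega^2\phi'^2|u_k|^2$.

For (2.2), multiply $\Delta\psi=\omega$ by $\int_{-\infty}^\psi\mathbf 1_J$ and integrate over $\mathcal B$. The left side of (2.2) is then at most $|J|\big(\int_{\mathcal B}|\omega|+\int_{\partial\mathcal B}|u_k|\big)$. $\square$

The next lemma says that level lines of a solution of $Lg=0$ can cross a band of streamlines only at a definite cost.

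**Lemma 2.2.** *Let $g,\Psi$ be continuous on a closed convex set $\mathcal O$. Let $\mathcal R=(a,a+\sigma)\times(b,b+c)$ and $V=\{(g,\Psi)\in\mathcal R\}$. Assume that $V\subset\Omega$ is bounded and disjoint from $\partial\mathcal O$, and that $Lg=0$ and $\Psi=\psi$ on $V$. If the image under $(g,\Psi)$ of some loop in $\mathcal O\setminus V$ has nonzero winding number about $\mathcal R$, then*
$$\sigma^2c\le C\int_V\Big(|\nabla g|^2+\frac{\sigma^2}{c^2}|u_k|^2\Big).$$

*Proof.* Each component of $V$ is mapped properly into $\mathcal R$, and so has a degree. The winding number of the image loop is the sum of these degrees, weighted by the winding numbers of the loop about the components. Hence some component $V'$ has nonzero degree.

The Jacobian of $(g,\psi)$ is $u_k\cdot\nabla g$. Let $\beta,\phi$ be bump functions of height one, compactly supported in the two sides of $\mathcal R$ and scaled to their lengths. Then
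$$\frac{\sigma c}C\le\Big|\int_{V'}\beta(g)\phi(\psi)\,u_k\cdot\nabla g\Big|=\Big|\int_{V'}\nabla\big(\beta(g)\phi(\psi)\big)\cdot\nabla g\Big|\le C\int_V\Big(\frac{|\nabla g|^2}\sigma+\frac{|u_k||\nabla g|}c\Big).$$
Young's inequality completes the proof. $\square$

In each application the loop has four arcs, mapped in turn to the right of, above, to the left of, and below $\mathcal R$, or in the reverse order.

### 2.2. The vorticity in a neck

We construct scales $1=s^0_k\ll s^1_k\ll\cdots$, speeds $w_0<w_1<\cdots$, and flows $v^0=u,v^1,\dots$ with $v^j\to w_je_1$ at infinity. For $j\ge1$ we will have $u_k(s^j_k\,\cdot)\to v^j$ locally uniformly away from the origin.

Suppose this has been done up to index $j$. Fix $R_j\ge2$ such that $|v^j-w_je_1|<w_j/20$ for $|z|\ge R_j$, and set
$$s^{j+1}_k=\inf\Big\{r\ge R_js^j_k:\ \max_{S_r}|u_k-w_je_1|\ge w_j/10\Big\}\in(0,\infty].$$
Then $s^j\ll s^{j+1}$. We call $\{R_js^j\le|z|\le s^{j+1}\}$ the $j$-th *neck*. Integration along circles from the axis shows that there
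$$
|\psi-w_jy|\le w_j|y|/6. \tag{2.3}
$$

Let $\delta>0$ be a small constant, fixed below. For large $s$ in the neck, let $U(s)$ be the component of $\mathbb H\cap\{\psi>\delta\sqrt s\}$ that contains $(0,s)$. Put
$$\mu_\pm(s)=\sup\{\omega_\pm(z):\ z\in U(s)\cup(\mathbb H\setminus B_s)\}.$$

**Proposition 2.3.** *For every sequence of finite radii with $s^j_k\ll s_k\le s^{j+1}_k$,*
$$s_k\,\mu_+(s_k)=O(1),\qquad s_k\,\mu_-(s_k)\to0.$$

*Proof.* We argue by induction on $j$. Fix a sign, and write $\mu=\mu_\pm(s)$, $c=\delta\sqrt s$ and $U=U(s)$. We may assume $\mu>0$. Fix $r_0\ge R_0$, independent of $k$, and let $\mathcal D=\mathbb H\cap\{r_0<|z|<s\}$.

By (2.3), the set $\mathcal D\cap\{\psi\le0\}$ lies in the annuli $s^i\le|z|\le R_is^i$, $1\le i\le j$. Every point of $\mathbb H$ with $s/16\le|z|\le s$ and $\psi>c$ belongs to $U$.

Let $b$ solve $Lb=0$ in $\mathcal D$, with $b=\omega_\pm/\mu$ on $S_s$ and $b=0$ on the rest of the boundary. Then $0\le b\le1$. Extend $b$ by zero to $B_{r_0}$, and put
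$$g=\pm\omega-\mu b.$$

**Step 1. The outer boundary has little influence near the wake.** Let $\beta_0$ vanish on $(-\infty,-1]$. Let $\beta_0'$ be supported in $[-1,19]$, continuous, linear on $[-1,0]$ and on $[0,19]$, with $\beta_0'(0)=1/10$. Then $\beta_0(2)\le1/4$ and $\beta_0(19)=1$. Let $\chi\ge0$ be smooth, zero on $[-\frac14,\frac14]$ and one outside $(-\frac12,\frac12)$. Set
$$\beta=\beta_0(\psi/c)+\chi(x/s),\qquad h=(b-\beta)_+\in H_0^1(\mathcal D).$$
The support of $h$ lies in $\{\psi\le19c\}$, and so has area $o(s^2)$. Testing the equation for $b-\beta$ with $h$ gives
$$\int|\nabla h|^2=\int h\Big(\frac{\beta_0''}{c^2}|u_k|^2+\frac{\beta_0'}c\,\omega+L\big(\chi(x/s)\big)\Big).$$

By (2.2), the set $\{-c<\psi<0\}$ contributes at most $CR_js^j/c=o(\sqrt s)$ to the first term. The second term is $o(\sqrt s)$ by the Cauchy–Schwarz inequality. The function $L(\chi(x/s))$ is bounded by $C/s$ and supported in the neck, where $|u_k|\ge w_0/2$. If $\delta$ is small, it is absorbed by half of the first term, since $\beta_0''=-1/190$ on $(0,19)$. This fixes $\delta$, independently of $j$ and $r_0$. We obtain
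$$
\int|\nabla h|^2+c^{-2}\int_{\{\psi>0\}}h|u_k|^2=o(\sqrt s). \tag{2.4}
$$

For $|x|\ge s/8$ the support of $h$ has height $O(\sqrt s)$. Hence there are $x_\pm$, with $\pm x_\pm\in(s/8,s/4)$, such that $h\le1/8$ on the lines $x=x_\pm$. On these lines $b<1/2$ wherever $\psi\le2c$. Let
$$\mathcal O=\{|z|\le s,\ y\ge0,\ x_-\le x\le x_+\},$$
and let $Q$ be the path component of $\mathcal O\setminus U$ that contains the bottom side. We claim that
$$
b\le2/3\quad\text{in }Q. \tag{2.5}
$$

Suppose $b(z)>2/3$ at some $z\in Q$. We form a loop from four arcs.

1. By the maximum principle, a path in $\{b>2/3\}$ joins $z$ to $\partial\mathcal O$. At its endpoint $\psi>2c$.
2. Continue along $\partial\mathcal O\cap\{\psi\ge2c\}$ to the point of $\{x=x_+\}$ where $\psi=2c$.
3. Descend this line to the level $\psi=c$.
4. Return to $z$ within $Q$.

Apply Lemma 2.2 to $b$, with $\Psi=\psi$ on $U$, $\Psi=c$ elsewhere, and $\mathcal R=(\frac12,\frac23)\times(c,2c)$. On $V$ we have $h>1/4$ and $|\nabla b|\le|\nabla h|+C|u_k|/c$. So (2.4) gives $c=o(\sqrt s)$, which is false. This proves (2.5).

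**Step 2. A moment bound.** We have $g_+\le\omega_\pm$, and $g_+$ vanishes on $S_s$ and on the axis. Extended by zero, it satisfies $Lg_+\ge0$ in $\{|z|>r_0\}$.

Let $\phi\in C^{1,1}$ vanish on $(-\infty,-1]$, with $\phi''=2$ on $(-1,0)$, $\phi''=-1/(2c)$ on $(0,2c)$, and $\phi''=0$ beyond. Thus $1\le\phi'\le2$ on $(0,\infty)$. Testing with $(1-\chi_{r_0})\phi(\psi)$ bounds the quantity
$$M:=\int_{\{\psi>0\}}(1-\chi_{r_0})\,g_+\Big(\frac{|u_k|^2}c\mathbf 1_{\{\psi<2c\}}+|\omega|\Big)$$
as follows:
$$M\le C\int_{\mathcal D}g_+\omega_++C\int_{\mathcal D\cap\{-1<\psi<0\}}\omega_\pm|u_k|^2+\frac C{r_0}\int_{\mathcal D\cap B_{2r_0}}(1+y)\,\omega_\pm .$$

The first term is bounded for the sign $+$ and vanishes for the sign $-$. By (2.2), the second is at most $C\sum_{i=1}^jR_is^i\mu_\pm(s^i)$, to which the induction hypothesis applies. The third converges to the expression in (1.4) for $u$. Therefore
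$$
M=O(1)\ \text{ for the sign }+,\qquad\lim_{r_0\to\infty}\limsup_{k\to\infty}M=0\ \text{ for the sign }-. \tag{2.6}
$$

Next test $Lg=0$ with $\min(g_+,\mu)\vartheta$, where $\vartheta\ge0$ vanishes on $B_{2r_0}$. This gives
$$\int_{\{0<g<\mu\}}\vartheta|\nabla g|^2\le\mu\int g_+|L^*\vartheta|.$$
First take for $\vartheta$ a cutoff in $\psi/c$ supported in $(\frac14,2)$. Then take the product of a cutoff in $\psi/c$ supported in $(-\infty,2)$ and a cutoff in $|x|/s$ supported in $(\frac1{32},\frac14)$. In both cases $|L^*\vartheta|\le C(c^{-2}|u_k|^2+c^{-1}|\omega|)$. Hence
$$
\int_{W\cap\{0<g<\mu\}}|\nabla g|^2\le\frac{C\mu M}c,\qquad W=\Big\{\frac c2<\psi<c\Big\}\cup\Big\{\psi\le c,\ \frac s{16}<|x|<\frac s8\Big\}. \tag{2.7}
$$

**Step 3. Conclusion.** By the maximum principle, a path in $(\mathbb H\setminus B_{r_0})\cap\{\pm\omega>5\mu/6\}$ joins $S_{r_0}$ to $U\cup(\mathbb H\setminus B_s)$. Stop it when it first meets $\overline U\cup\{x=x_\pm\}$. The stopped path lies in $Q$, so $g>\mu/6$ on it by (2.5).

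Suppose it ends on $\{x=x_\pm\}$. Then on one side it meets every vertical line with $s/16<|x|<s/8$ at a point where $\psi\le c$. Since $g=0$ on the axis, the left side of (2.7) is at least $\mu^2s/(Cc)$. So $\mu s\le CM$.

Otherwise prolong it slightly into $U$, keeping $g>\mu/6$. Continue in $U$ to $S_s$, and then along $S_s$, where $g\le0$, to the axis. Return along the axis and $S_{r_0}$, where $\psi<c/2$. Apply Lemma 2.2 on the half-disc, with $g$ extended continuously to $B_{r_0}$, $\Psi=\psi$, and $\mathcal R=(\frac\mu{12},\frac\mu6)\times(\frac c2,c)$. On $V$ we have $\mu\le12g$. So (2.7) gives $\mu^2c\le C\mu M/c$, and again $\mu s\le CM$.

The constant does not depend on $r_0$, and (2.6) completes the proof. $\square$

We deduce that the velocity does not drift in a neck. Choose $\rho_k$ with $s^j\ll\rho_k\ll s^{j+1}$ and $\bar u_k(\rho_k)\to w_je_1$. Then
$$
|\omega(z)|\le\frac C{|z|+y^2}+\frac C{s^{j+1}}\qquad\text{for }\rho_k\le|z|\le s^{j+1}. \tag{2.8}
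$$
Indeed, Proposition 2.3 holds for every sequence of radii, hence uniformly for $\rho_k\le s\le s^{j+1}$. Let $z\in\mathbb H$. If $\psi(z)^2\le4\delta^2|z|$, take $s=|z|$. Otherwise take $s=\min\big(s^{j+1},\psi(z)^2/(4\delta^2)\big)$. In this case $z\in U(s)$ by (2.3), as one sees by moving along a circle to the $y$-axis and then upwards.

We have $\frac d{dr}\bar u_k(r)=\frac{e_1}{2\pi}\int_0^{2\pi}\omega\sin\theta\,d\theta$. By (2.8) this is $O(r^{-3/2}+1/s^{j+1})$. Thus
$$
|\bar u_k(r)-w_je_1|\le o(1)+Cr/s^{j+1}\qquad\text{for }\rho_k\le r\le s^{j+1}. \tag{2.9}
$$

### 2.3. Extraction of the eddies

If $s^{j+1}_k=\infty$ along a subsequence, the construction stops. Otherwise put $s=s^{j+1}_k$ and
$$v_k(z)=u_k(sz),\qquad\tilde\psi_k(z)=s^{-1}\psi_k(sz),\qquad\varpi_k(z)=s\,\omega_k(sz).$$
The fields $v_k$ are bounded in $L^\infty$, with gradients bounded in $L^2$. By Proposition 2.3, outside any neighbourhood of the origin $\varpi_k$ is bounded, and its negative part tends to zero in $\mathbb H$.

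A subsequence of $v_k$ therefore converges, locally uniformly away from the origin, to some $v=\nabla^\perp\tilde\psi$. Its vorticity $\varpi$ is nonnegative in $\mathbb H$, and is bounded by (2.8). So $v$ is continuous. By (2.9), $v(0)=w_je_1$, while $\max_{S_1}|v-w_je_1|=w_j/10$. Hence $\varpi\not\equiv0$.

Let $z,z'$ lie in one component of $\mathbb H\cap\{\tilde\psi\ne0\}$. We claim that
$$
\varpi_k(z)-\varpi_k(z')\to0. \tag{2.10}
$$
If not, after exchanging the points and passing to a subsequence, $\varpi_k(z')<a<a+\sigma<\varpi_k(z)$ for some $a,\sigma>0$. Join $z$ to $z'$ by a path on which $|\tilde\psi_k|>c$, with $c>0$ fixed.

By the maximum principle and (K1), $z$ can be joined to the rescaled obstacle within $\{\varpi_k>a+\sigma\}$. Likewise $z'$ can be joined to the obstacle or the axis within $\{\varpi_k<a\}$. Close the loop along the obstacle and the axis, where $\tilde\psi_k=0$.

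Apply Lemma 2.2 in the original variables. Take $\mathcal O=\overline{\mathbb H}$, $g=\omega$ extended continuously to $K$, and $\mathcal R=(\frac as,\frac{a+\sigma}s)\times\pm(\frac{cs}2,cs)$, with the sign of $\tilde\psi(z)$. On $V$ we have $s^{-2}\le\omega^2/a^2$. So the lemma and (2.1) give $s^{-1}\le Cs^{-2}$, which is false. This proves (2.10).

It follows that $\varpi$ is constant on each component of $\{\tilde\psi\neq0\}$, and that $\varpi_k\to\varpi$ pointwise there. Thus $v^{j+1}:=v$ satisfies the hypotheses of Theorem 1.5. We let $w_{j+1}>w_j$ be its speed at infinity. This completes the inductive construction.

The eddy of $v^j$ lies in $1\le|z|\le R_j$. By Theorem 1.5(i), it accounts for at least $w_0^2/C$ of the Dirichlet integral. The corresponding annuli in the original variables are disjoint. So the construction stops at a finite index $N\ge0$, and (2.9) gives
$$
\ell(u_k)\to w_N. \tag{2.11}
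$$

### 2.4. The dissipation in the eddies

It remains to show that $N=0$. Assume $N\ge1$ and fix $1\le j\le N$. Rescale by $s=s^j_k$ as above, drop the tildes, and put $\nu=1/s$. Then $\nu\Delta\varpi_k=v_k\cdot\nabla\varpi_k$. We use the notation of Theorem 1.5 for $v=v^j$. The interval $[a^-,a^+]$ does not meet $(-1,1)$.

For $\alpha>0$ let $U^\alpha_k$ be the component of $\mathbb H\cap\{\psi_k>\alpha\sqrt\nu\}$ that contains $(0,1)$. Put
$$\varepsilon(\alpha)=\limsup_{k\to\infty}\ \sup\{|\varpi_k(z)|:\ z\in U^\alpha_k\ \text{ or }\ |z|\ge\alpha^2/\delta^2\}.$$
This function is nonincreasing. Since $\psi>0$ on the positive $y$-axis, Proposition 2.3 for the $(j-1)$-th neck shows that it is finite. The same proposition for the $j$-th neck, at radii $\alpha_k^2s/\delta^2$ with $\alpha_k\to\infty$ slowly, shows that
$$
\varepsilon(\alpha)\to0\quad\text{as }\alpha\to\infty. \tag{2.12}
$$

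**Step 1. The eddies lie downstream.** Suppose $a^+\le-1$. By (2.12), $h_k=(\varpi_k-\gamma/2)_+\mathbf 1_{\mathbb H}$ is supported in a fixed disc. Let $\eta(x)$ decrease from $1$ to $0$ in $(-\frac34,-\frac14)$. In that strip $v_{k,1}>0$ on the support of $h_k$. Testing with $h_k\eta^2$ therefore gives
$$\int\eta^2|\nabla h_k|^2\le4\int h_k^2\eta'^2\le C.$$
But $\eta h_k\to\frac\gamma2\mathbf 1_E$ a.e., and this function is not in $H^1$. Hence $a^-\ge1$.

This holds for every $j$. By Theorem 1.5(i) and the definition of the necks, there is then $\theta>0$ such that, in the original variables,
$$u_{k,1}-\theta u_{k,2}\ge\theta\quad\text{on }\{x\le\theta y\}\cap\mathbb H\setminus B_{R_0}.$$
For small $\kappa>0$ the function $e^{\kappa(x-\theta y)}$ is a supersolution for $L$ on this set. Consequently
$$
|\omega_k|\le Ce^{\kappa(x-\theta y)}\quad\text{there.} \tag{2.13}
$$
In the rescaled integrals below $x$ is bounded above. By (2.13), the part outside a large fixed disc is exponentially small in $1/\nu$, and we disregard it.

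**Step 2. The layer along the dividing streamline.** Extend $f$ by zero. Its graph is a streamline of $v$. Let $\tau(x)$ be the signed integral of $|v|\,dl$ along it from the origin, and put $\tau^\pm=\tau(a^\pm)$.

Over any compact interval avoiding $\{0,a^-,a^+\}$, we have $\partial_y\psi_k\ge1/C$ near the graph. There we use the von Mises variables $(x,\xi)$, with $\xi=\psi_k/\sqrt\nu$, and write $\varpi_k=Z_k(x,\xi)$. Along a subsequence $Z_k$ converges weakly-$*$ on compact sets to some $Z$.

The limit is bounded for $x$ away from zero, and vanishes for $x<0$ by (2.13). For $x\in(a^-,a^+)$ it is nonnegative for all $\xi\in\mathbb R$. For the other values of $x$ it is odd in $\xi$ and nonnegative for $\xi>0$.

For a test function $\varphi(x,\xi)$,
$$
(\nu\Delta+v_k\cdot\nabla)\varphi=v_{k,1}\varphi_x+|v_k|^2\varphi_{\xi\xi}+\sqrt\nu\,(\varpi_k\varphi_\xi+2\psi_{k,x}\varphi_{x\xi})+\nu\varphi_{xx}. \tag{2.14}
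$$
Multiply by $\nu^{-1/2}\varpi_k$ and integrate. Using $v_{k,1}\,dy=\sqrt\nu\,d\xi$ and $d\tau=|v|^2dx/v_1$, we get in the limit
$$\partial_\tau Z=\partial_\xi^2Z\qquad\text{for }\tau\notin\{0,\tau^-,\tau^+\}.$$

At each of the three exceptional values, the two one-sided traces of $Z$ agree on $\{\xi>0\}$. To see this, let $x_0\in\{0,a^-,a^+\}$ and $\phi\in C_c^\infty(\alpha,\infty)$ with $\alpha>0$. Use the test function
$$\phi(\psi_k/\sqrt\nu)\,\chi\big((x-x_0)/r\big)\,\mathbf 1_{U_k^\alpha},$$
where $\chi$ is a bump function equal to $1$ near $0$.

For large $k$ its support lies in a disc about $(x_0,0)$ of radius $r'$, where $r'\to0$ as $r\to0$. On the support $|\varpi_k|\le\varepsilon(\alpha)+1$. The estimate (2.2) is invariant under our rescaling. So all terms of (2.14) except the first contribute $O(r')$ in the limit, and
$$\iint Z\phi\;\partial_x\big(\chi((x-x_0)/r)\big)\,d\xi\,dx=O(r').$$
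Letting $r\to0$ shows that the traces agree.

**Step 3. The first moment of $Z$ is the energy dissipated upstream.** Let $\eta(x)$ decrease from $1$ to $0$, with $\eta'$ compactly supported in $(0,a^-)$ or in $(a^+,\infty)$. Test the vorticity equation in the upper half of the fluid domain with $\psi_k\eta$. There are no boundary terms, and
$$
\frac1\nu\int_{\mathbb H}\varpi_k\psi_kv_{k,1}|\eta'|=\int_{\mathbb H}\varpi_k^2\eta+\int_{\mathbb H}\varpi_k(2\psi_{k,x}\eta'+\psi_k\eta''). \tag{2.15}
$$
The last integral tends to zero, because $\varpi_k\to0$ pointwise and boundedly over the support of $\eta'$.

To control large $\xi$ on the left side, take $\phi\in C^{1,1}$ vanishing below $\alpha\sqrt\nu$, with $\phi''=(\alpha\sqrt\nu)^{-1}$ on $(\alpha\sqrt\nu,2\alpha\sqrt\nu)$ and $\phi''=0$ beyond. Test the subsolution $|\varpi_k|$ with $\phi(\psi_k)\eta\mathbf 1_{U^\alpha_k}$. This gives
$$\frac1\nu\int_{U_k^\alpha}|\varpi_k|\,\phi\,v_{k,1}|\eta'|\le\int_{U_k^\alpha}|\varpi_k|\Big(\eta\big(\phi''|v_k|^2+|\varpi_k|\big)+C|\eta'|+\phi|\eta''|\Big).$$
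By (2.2), the upper limit of the right side is at most $C(\varepsilon(\alpha)+\varepsilon(\alpha)^2)$.

Over the support of $\eta'$, within the fixed disc, $v_{k,1}>0$ and the set $\{\psi_k>\alpha\sqrt\nu\}$ lies in $U^\alpha_k$. Also $\phi(\psi_k)\ge\psi_k/2$ where $\xi\ge3\alpha$. So by (2.12) we may pass to the limit in (2.15):
$$
\lim_{k\to\infty}\int_{\mathbb H}\varpi_k^2\eta=\int|\eta'(x)|\int_0^\infty\xi Z(x,\xi)\,d\xi\,dx. \tag{2.16}
$$

The left side depends only on which of the two intervals contains the support of $\eta'$. Hence $\int_0^\infty\xi Z\,d\xi$ equals a constant $M_j^-$ on $(0,a^-)$, and a constant $M_j^+$ on $(a^+,\infty)$. The integral of $\omega^2$ is invariant under rescaling. Comparing the cutoffs at different scales in (2.16) gives
$$
0<\tfrac12D(u)\le M_1^-,\qquad M_j^+\le M_{j+1}^-\ \ (j<N),\qquad M_N^+\le\tfrac12\lim_kD(u_k). \tag{2.17}
$$

**Step 4. Amplification of the moment.** For $0<\tau<\tau^-$, the function $Z$ evolves by the Dirichlet heat flow on $\{\xi>0\}$. For each $\alpha>0$, the integral $\int(\xi-\alpha)_+Z\,d\xi$ is nondecreasing in $\tau$. So the measures $\xi Z\,d\xi$ are tight as $\tau\downarrow0$. By Step 2 they converge to $M_j^-\delta_0$. The heat kernel representation then yields
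$$Z=M_j^-\,\frac{\xi}{2\sqrt\pi\,\tau^{3/2}}\,e^{-\xi^2/(4\tau)}\qquad(0<\tau<\tau^-).$$

For $\tau^-<\tau<\tau^+$, $Z$ is a bounded nonnegative solution on the whole line. It therefore dominates the heat flow of the profile above at $\tau^-$, extended by zero to $\xi<0$. After $\tau^+$, the Dirichlet heat flow preserves the first moment.

Let $X,Y$ be independent centred Gaussian variables, with variances $2\tau^-$ and $2(\tau^+-\tau^-)$. We have shown that
$$\frac{M_j^+}{M_j^-}\ge\frac1{\tau^-}\,\mathbb E\big[X_+(X+Y)_+\big].$$
For standard Gaussians with correlation $\cos\vartheta$, integration in polar coordinates shows that the product of the positive parts has mean $\big(\sin\vartheta+(\pi-\vartheta)\cos\vartheta\big)/(2\pi)$. Here $\tan\vartheta=t$, where $t^2=(\tau^+-\tau^-)/\tau^-$. Applying (1.6) at $x_0=0$, where $v_1=w_{j-1}$, we obtain
$$
\frac{M_j^+}{M_j^-}\ge1+\frac{t-\arctan t}\pi>\frac{w_j}{w_{j-1}}. \tag{2.18}
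$$

**Step 5. Conclusion.** Multiply (2.18) over $j$ and use (2.17). This gives
$$\lim_kD(u_k)>\frac{w_N}{w_0}D(u).$$
On the other hand, (K2) and (2.11) give
$$D(u_k)=\ell(u_k)F(u_k)\to w_NF(u)=\frac{w_N}{w_0}D(u).$$
This is a contradiction, so $N=0$. Hence $\ell(u_k)\to w_0$ and $D(u_k)\to D(u)$. Together with the weak convergence of $\nabla u_k$, this proves Theorem 1.3. $\square$

## 3. Proof of Theorem 1.2

Assume that $0$ is the only element of $\mathcal S$ with $\ell=0$. By reflection it suffices to treat $\lambda>0$.

**Step 1. Continuity of $\ell$.** For each $\Lambda$, the function $\ell$ is continuous on $\mathcal S\cap\{D\le\Lambda\}$ in the $L^2_{\rm loc}$ topology. At $u\ne0$ this is Theorem 1.3.

If $u_k\to0$, then $F(u_k)\to0$, and $\ell(u_k)$ is bounded by (1.5). So $D(u_k)=\ell(u_k)F(u_k)\to0$, and (1.5) gives $\ell(u_k)\to0$.

**Step 2. A continuum of solutions.** Fix $q_*\ge1$. For $R>2$ and $q\in[0,q_*]$, consider the symmetric solutions of (1.1) in $\Omega\cap B_R$ with $u=qe_1$ on $S_R$. Testing with $u-qe_1+qV$ gives $D(u)=qF(u)$. By (1.3), $D(u)\le\Lambda(q_*)$, uniformly in $R$.

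For $q=0$ the only solution is $0$, and it has index one. The Leray–Schauder continuation theorem therefore gives a compact connected set $\mathcal C_R$ of such solutions, containing $0$ and a solution $u_R$ with $q=q_*$. By (1.5), $D(u_R)\ge q_*^2/C$. Hence
$$F(u_R)\ge q_*/C,$$
where $C$ depends only on $K$.

Extend each solution by its constant value outside $B_R$. All the sets $\mathcal C_R$ then lie in one compact subset of the metric space $L^2_{\rm loc}$. Along a sequence $R\to\infty$ they converge in Hausdorff distance to a connected set
$$\mathcal C\subset\mathcal S\cap\{D\le\Lambda(q_*)\}.$$
This set contains $0$ and a solution $u_*$ with $F(u_*)\ge q_*/C$.

**Step 3. The value $\lambda$ is attained.** Since $u_*\ne0$, we have $\ell(u_*)\ne0$. By (K2), $\ell(u_*)=D(u_*)/F(u_*)>0$.

If $\ell(u_*)\le\lambda$, then $D(u_*)\le\lambda F(u_*)$. By (1.3) this bounds $F(u_*)$ in terms of $\lambda$ and $K$ alone, which is impossible for large $q_*$. Thus, for large $q_*$,
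$$\ell(0)=0<\lambda<\ell(u_*).$$
By Step 1, $\ell(\mathcal C)$ is an interval. Hence some $u\in\mathcal C$ satisfies $\ell(u)=\lambda$. $\square$
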